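\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\fat}{fat}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\EE}{\mathbb{E}}

\title[Sample compression in Cartesian products of chains]{A nearly quadratic lower bound for sample compression in Cartesian products of chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sample compression conjecture asserts that every subset of a hypercube of VC-dimension $d$ has a sample compression scheme of size $O(d)$. It holds for ample sets and is open in general. For subsets of Cartesian products of chains, i.e., for classes of real-valued functions, the VC-dimension is replaced by the fat-shattering dimension. Uniformly approximate compression schemes of size bounded in terms of this dimension are known to exist.

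We prove that the real-valued form of the conjecture is false. For every fixed scale $\gamma>0$, there are classes of $[0,1]$-valued functions of $\gamma$-fat-shattering dimension at most $d$ for which every compression scheme keeps $\Omega(d^2/\log^2 d)$ examples. This holds for improper schemes with any finite amount of side information, even if the samples have only the labels $0$ and $1$ and any error smaller than $1/2$ is tolerated. The samples are the chambers of the coset complex of a finite group without short coset cycles. We extend them to total functions by a random blurring procedure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Avant-propos}
Let $S$ be a subset of a Cartesian product $\prod_{x\in X}U_x$, viewed as a class of functions on $X$. A \emph{sample} of $S$ is the restriction of some $f\in S$ to a finite set $Y\subseteq X$. A \emph{sample compression scheme} \cite{LW} keeps a few examples of each sample and a few bits of side information. From these, a reconstructor who does not know $Y$ must recover all values of the sample. Floyd and Warmuth \cite{FW} conjectured that $O(d)$ examples suffice for every $S\subseteq\{0,1\}^X$ of VC-dimension $d$. For ample sets $d$ examples suffice \cite{MW}, see also \cite{CCMW}. For arbitrary sets, the bound $2^{O(d)}$ of Moran and Yehudayoff \cite{MY} was recently improved to $O(d^2\log^2d)$ by Cai et al.~\cite{Cai}. The known lower bounds are linear.

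Chepoi and Maat \cite{CM} extended ampleness from hypercubes to Cartesian products. They also described the dimensions used in multiclass learning through the minor-subproducts that a set shatters. It is natural to ask for which dimensions the compression conjecture survives the passage to larger factors. For some of them there is no bounded scheme at all. This is so for the DS-dimension \cite{Pa} and for the VC-dimension of partial classes \cite{AHHM}, see also \cite{Pa2}.

When the factors are chains, the standard parameter is the \emph{fat-shattering dimension} $\fat_\gamma$ at scale $\gamma$ \cite{KS}. Its finiteness at all scales characterizes uniform convergence \cite{ABCH}. Here bounded schemes do exist: Hanneke, Kontorovich, and Sadigurschi \cite{HKS} reconstruct every value of the sample up to an error $\epsilon$, with size at most exponential in $\fat_\gamma$ for some $\gamma$ proportional to $\epsilon$. In terms of the larger pseudo-dimension, nearly quadratic size suffices \cite{Cai}. If only the average squared loss has to be reproduced, then nearly linear size in the fat-shattering dimension suffices \cite{ZYW}. The real-valued form of the conjecture says that linear size also suffices for uniform reconstruction. We show that it fails by almost a full power of the dimension.

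\subsection{Our approach}
The construction has three layers.

The first is a finite set of \emph{positions} that imitates an infinite ordered set: any $n$ positions have many common successors. A finite strict order cannot have this property. We therefore use asymmetric relations $\prec_1\subseteq\prec_2\subseteq\cdots$ such that $\prec_s$ composed with $\prec_{s'}$ is contained in $\prec_{s+s'}$.

The second layer is a family of binary samples, each having one point in every position. Given any $n$ examples of a sample, the labels at their common successors are unpredictable. A tree-like family of this kind could be compressed by rooting the tree. We close it up into a finite homogeneous family using the highly acyclic groups of Otto \cite{Ot}. Coset complexes of finite groups were used for a similar purpose by Brukhim et al.~\cite{BCDMY} to construct pseudo-cubes.

The third and main layer extends each sample to a total function. We mark labeled points at random with probability $n^{-1/2}$ and let the marked ones propagate labels away from the sample. A point is \emph{blurred} towards the value $1/2$ if it is a common successor of the marked points that reach it. A blurred region is remembered as long as a marked point of it is retained. Every later region then consists of successors of that point. Hence all remembered regions fit into the oldest one, once its radius is tripled. After averaging over geometrically growing radii, this tripling changes the function very little. The oldest region is described by about $n^{1/2}$ marked points, and about $n^{1/2}$ points escape the marking. Balancing these two quantities gives the exponent $2$.

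\subsection{Our results}
An $(n,b)$-compression scheme keeps at most $n$ examples and $b$ bits, and reconstructs each value of the sample with error less than $1/2$ (Definition~\ref{def:scheme}). This is the weakest nontrivial requirement, since the constant function $1/2$ has error at most $1/2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. For every $\gamma\in(0,1/2]$ and all integers $n\ge c^{1/\gamma}$ and $b\ge0$, there exist a finite set $X$ and a finite set $S\subseteq[0,1]^X$ such that
\begin{enumerate}
\item $\fat_\gamma(S)\le c^{1/\gamma}\sqrt n\,\log n$;
\item $S$ has no $(n,b)$-compression scheme, even for its samples with values in $\{0,1\}$.
\end{enumerate}
\end{theorem}

The dimension in (1) does not depend on $b$, so one class can defeat all finite amounts of side information.

\begin{corollary}\label{cor:one}
For every $\gamma\in(0,1/2]$ there is $c_\gamma>0$ such that for all large $d$ the following holds. Some countable class $S$ of $[0,1]$-valued functions with $\fat_\gamma(S)\le d$ has no $(n,b)$-compression scheme with $n\le c_\gamma d^2/\log^2d$ and $b<\infty$.
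\end{corollary}

Thus, for every accuracy $\epsilon<1/2$, no choice of the scale $\gamma=\gamma(\epsilon)$ yields schemes of size $O(\fat_\gamma^{\,a})$ with $a<2$. To our knowledge, this is the first superlinear lower bound in terms of a dimension that bounds the compression size from above.

The result has a purely combinatorial form. Say that $S\subseteq\{0,\ldots,L\}^X$ \emph{gap-shatters} $Z\subseteq X$ if there are integers $a_z$, $z\in Z$, such that the projection of $S$ on $Z$ meets each of the $2^{|Z|}$ boxes whose $z$th factor is $\{0,\ldots,a_z-1\}$ or $\{a_z+1,\ldots,L\}$. The largest size of such a set $Z$ is a $\Psi$-dimension \cite{BCHL}. In the language of \cite{CM}, it is the $\mathcal M$-density for a set $\mathcal M$ of binary minor-subproducts. It differs from the pseudo-dimension only in that one value is skipped in each factor.

\begin{corollary}\label{cor:two}
Fix $L\ge2$. For all large $n$ and all $b$, there is a finite set $S\subseteq\{0,\ldots,L\}^X$ whose gap-shattered sets have size $O_L(\sqrt n\log n)$, and whose samples cannot be reconstructed with error less than $L/2$ from $n$ examples and $b$ bits.
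\end{corollary}

These results do not settle the binary conjecture, see Section~\ref{sec:remarks}.

\subsection{Organization}
Section~\ref{sec:prelim} contains the definitions and the cited tools. In Section~\ref{sec:chambers} we construct the samples and prove that they are incompressible. In Section~\ref{sec:blur} we extend them to total functions. In Section~\ref{sec:fat} we bound the fat-shattering dimension and deduce the results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Fat-shattering and compression}

\begin{definition}[Fat-shattering]
A set $Z\subseteq X$ is \emph{$\gamma$-shattered} by $S\subseteq[0,1]^X$ if there is $\tau\in[0,1]^Z$ with the following property: for each $\varepsilon\in\{-1,1\}^Z$, some $f\in S$ satisfies $\varepsilon_z(f(z)-\tau_z)\ge\gamma$ for all $z\in Z$. The largest size of a $\gamma$-shattered set is denoted by $\fat_\gamma(S)$.
\end{definition}

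\begin{definition}[Compression schemes]\label{def:scheme}
An \emph{$(n,b)$-compression scheme} for $S\subseteq[0,1]^X$ is a map $\rho$ that assigns a function $X\to\mathbb R$ to each pair consisting of a sample of size at most $n$ and a string in $\{0,1\}^b$, subject to the following condition. For each $f\in S$ and each finite $Y\subseteq X$, there are $Y'\subseteq Y$ with $|Y'|\le n$ and $\iota\in\{0,1\}^b$ such that $|\rho(f|_{Y'},\iota)(y)-f(y)|<1/2$ for all $y\in Y$.
\end{definition}

\subsection{Clique trees}
A finite chordal graph has a \emph{clique tree} \cite{Ga}. This is a tree whose \emph{nodes} are the maximal cliques, such that the nodes containing any given vertex form a subtree. Root it at a node $R$. We say that $C$ is \emph{above} $C'$, and $C'$ is \emph{below} $C$, if $C$ lies on the path from $R$ to $C'$; equality is allowed. The \emph{separator} of an edge $CC'$ is $C\cap C'$. The separator of a node other than $R$ is that of the edge to its parent.

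A vertex $z$ is \emph{born} at the highest node $B(z)$ containing it. If two vertices are adjacent, then their birth nodes are comparable and the lower one contains both vertices. In particular, a vertex of a node strictly above $B(z)$ is adjacent to $z$ if and only if it belongs to $B(z)$.

\subsection{Acyclic groups}
For a set $\alpha$ of elements of a group $G$, let $G[\alpha]$ be the subgroup generated by $\alpha$. Otto constructed finite groups without short coset cycles and showed that their coset hypergraphs are locally acyclic. We use his result in the following form.

\begin{theorem}[\cite{Ot}]\label{thm:otto}
For every finite set $E$ and every integer $N$, there is a finite group $G$, generated by $E$ as a set of distinct involutions, such that:
\begin{enumerate}
\item $G[\alpha]\cap G[\beta]=G[\alpha\cap\beta]$ for all $\alpha,\beta\subseteq E$;
\item any at most $N$ pairwise intersecting cosets of the form $gG[\alpha]$, with $g\in G$ and $\alpha\subseteq E$, have a common element;
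\item the intersection graph of these cosets has no induced cycle of length between $4$ and $N$.
\end{enumerate}
\end{theorem}

\subsection{Two inequalities}
Both facts below are standard, see \cite{BLM}. A binomial variable with mean at most $W/6$ is at least $W$ with probability at most $2^{-W}$. If each of $\xi_1,\ldots,\xi_k$ is a sum of at most $t$ independent centered variables with values in $[-1,1]$, then
\begin{equation}\label{eq:max}
\EE\max_i\xi_i\le\sqrt{2t\ln k}.
\end{equation}

\section{The chamber system}\label{sec:chambers}

Fix $\gamma\in(0,1/2]$, $n\ge2$, and $b\ge0$, and set
\[
\Lambda=\lceil4/\gamma\rceil,\qquad h=2\cdot3^\Lambda,\qquad J=n^3,\qquad W=\lceil6\sqrt n\rceil,\qquad\theta=\lceil4\sqrt n\ln n\rceil .
\]
The numbers $1,3,\ldots,3^{\Lambda-1}$ are called \emph{radii}. Let $\nu\le n^{h+1}$ be the number of words of length at most $h$ over $\{1,\ldots,n\}$. Choose an integer $\ell$ such that
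\begin{equation}\label{eq:ell}
2^{\ell-1}>2^b\bigl((\nu+\ell)^\nu+1\bigr)^n .
\end{equation}

\subsection{Positions}

\begin{definition}[Positions]
A \emph{position} is a coloring of the words of length at most $h$ with $\nu+\ell$ colors, in which the color of the empty word is used only once. Let $T$ be the set of positions. For $1\le s\le h$, write $p\prec_sq$ if there is a word $u$ with $1\le|u|\le s$ such that $q(uv)=p(v)$ for all words $v$ with $|v|\le h-s$. For a set $K$, write $K\prec_sq$ if $p\prec_sq$ for all $p\in K$. This holds in particular when $K=\varnothing$.
\end{definition}

Thus a position records its recent history. This is an iterated form of the bounded labels of \cite{AAD}. Digraphs of large girth in which all small sets have a common successor were constructed, by a different method, in \cite{AHL}.

\begin{lemma}\label{lem:pos}
The following hold whenever the subscripts are at most $h$.
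\begin{enumerate}
\item The relation $\prec_s$ is irreflexive and contained in $\prec_{s+1}$, and $p\prec_sq\prec_{s'}r$ implies $p\prec_{s+s'}r$. In particular, $\prec_{h/2}$ is asymmetric.
\item For each $K\subseteq T$ with $|K|\le n$, at least $\ell$ positions $q$ satisfy $K\prec_1q$.
\item Each position belongs to at most $\nu$ distinct sets of the form $\{q:p\prec_sq\}$, $p\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $p\prec_sp$, then the color of the empty word is repeated. The inclusion is clear. If $u$ and $u'$ witness $p\prec_sq$ and $q\prec_{s'}r$, then $r(u'uv)=q(uv)=p(v)$ for $|v|\le h-s-s'$.

(2) Let $K\subseteq\{p_1,\ldots,p_n\}$ and set $q(iv)=p_i(v)$ for $|v|\le h-1$. At least $\ell$ colors remain for the empty word.

(3) The set $\{q:p\prec_sq\}$ depends only on the colors given by $p$ to the words of length at most $h-s$. These are determined by any member $q$ of the set together with the word $u$.
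\end{proof}

\subsection{Points, tokens, and chambers}
Let $m=2\ell4^\ell$. Let $E$ be the set of triples $(K,q,i)$ with $K\subseteq T$, $|K|\le n$, $K\prec_1q$, and $1\le i\le m$. For $p\in T$ set
\[
E_p^-=\{(K,q,i)\in E:p\in K\},\qquad E_p=\{(K,q,i)\in E:p\in K\cup\{q\}\}.
\]
Informally, the generator $(K,q,i)$ keeps the labeled points at the positions of $K$, keeps the point at $q$ but not its label, and replaces everything else.

Let $G$ be the group of Theorem~\ref{thm:otto} for $E$ and for an integer $N$ that is sufficiently large in terms of $n$ and $|T|$. Every subgraph to which we apply that theorem will have size bounded in terms of $n$ and $|T|$ alone.

\begin{definition}[Points, tokens, and chambers]
A \emph{point} at position $p$ is a pair $(p,gG[E_p])$. A \emph{token} at position $p$ is a pair $(p,gG[E^-_p])$. Let $X$ be the set of points. Let $\Gamma$ be the graph on all points and tokens in which two distinct vertices are adjacent if their cosets intersect. For $g\in G$, the \emph{chamber} $\Delta_g$ consists of the vertices whose cosets contain $g$.
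\end{definition}

We apply the relations $\prec_s$ to vertices through their positions. A chamber has exactly one point $x$ and one token $v$ at each position. We call $v$ the \emph{token of $x$} in this chamber. Since $E_p^-\subseteq E_p$, every chamber containing $v$ also contains $x$.

\begin{lemma}\label{lem:chambers}
\begin{enumerate}
\item The maximal cliques of $\Gamma$ are the chambers.
\item Two distinct chambers share at most $n$ tokens.
\item If $x$ is a point and $u\ne x$ is a vertex with $u\not\prec_1x$, then $x$ has the same token in all chambers containing both $u$ and $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A clique has at most one point and one token at each position. Apply Theorem~\ref{thm:otto}(2).

(2) No generator belongs to $n+1$ of the sets $E_p^-$. Hence, if $\Delta_g$ and $\Delta_{g'}$ share $n+1$ tokens, then $g^{-1}g'\in G[\varnothing]=\{1\}$.

(3) Let $p$ and $q$ be the positions of $u$ and $x$. If $p=q$, then $u$ is the token of $x$ in any such chamber. Otherwise $p\not\prec_1q$ gives $E_p\cap E_q\subseteq E_q^-$. Thus $u,x\in\Delta_g\cap\Delta_{g'}$ implies $g^{-1}g'\in G[E_q^-]$.
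\end{proof}

An induced subgraph $H$ of $\Gamma$ is \emph{small} if it has at most $N$ vertices. Small graphs are chordal. For each node $C$ of a clique tree of $H$, fix a chamber $\Delta(C)\supseteq C$. By maximality, $C=\Delta(C)\cap H$. In particular, \emph{each separator contains at most $n$ tokens}.

\subsection{Incompressible labels}
We now label the tokens by $0$ and $1$. The \emph{label of a point in a chamber} is the label of its token in that chamber.

\begin{proposition}\label{prop:hard}
The tokens can be labeled so that the following holds. Suppose that for each chamber, $S\subseteq[0,1]^X$ contains a function that agrees with the labels of the points in this chamber. Then $S$ has no $(n,b)$-compression scheme.
\end{proposition}

\begin{proof}
Label the tokens independently and uniformly at random. For each $K\subseteq T$ with $|K|\le n$, fix distinct positions $q_1,\ldots,q_\ell$ with $K\prec_1q_k$. Let $G_K$ be generated by the triples $(K,q_k,i)$, where $1\le k\le\ell$ and $1\le i\le m$.

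Consider a coset $P=gG_K$ and the chambers indexed by $P$. The generators of $G_K$ lie in $E_p^-$ for all $p\in K$. So these chambers have the same points and labels at the positions of $K$. No generator of $G_K$ lies in $E^-_{q_k}$, hence $G_K\cap G[E^-_{q_k}]=\{1\}$. So these chambers have $\ell|P|$ distinct tokens at $q_1,\ldots,q_\ell$. On the other hand, the generators $(K,q_k,i)$ lie in $E_{q_k}$. Thus each of their points at $q_k$ lies in at least $m$ of them, and they have at most $\ell|P|/m$ distinct points at $q_1,\ldots,q_\ell$.

For $\psi:X\to\{0,1\}$, count the elements $g'\in P$ such that $\psi$ gives the correct labels in $\Delta_{g'}$ at all of $q_1,\ldots,q_\ell$. This count is binomial with parameters $|P|$ and $2^{-\ell}$. It depends on at most $\ell|P|/m$ values of $\psi$. Let $\mu(K,P)$ be its maximum over $\psi$. By \eqref{eq:max},
\[
\EE\,\mu(K,P)\le|P|\bigl(2^{-\ell}+\sqrt{2\ell/m}\bigr)=2^{1-\ell}|P|.
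\]
Since $|T|\le(\nu+\ell)^\nu$, inequality \eqref{eq:ell} gives a labeling with $\sum_{K,P}\mu(K,P)<2^{-b}|G|$.

Suppose that $\rho$ is an $(n,b)$-compression scheme, and round its outputs to $\{0,1\}$. The sample of each chamber $\Delta_g$ is reconstructed exactly from some string and from its examples at some set $K$ of at most $n$ positions. For a given string, a given $K$, and a given coset $P$ of $G_K$, the input of $\rho$ is the same for all $g\in P$. It therefore serves at most $\mu(K,P)$ elements of $P$. Hence $|G|\le2^b\sum_{K,P}\mu(K,P)$, a contradiction.
\end{proof}

From now on we fix such a labeling.

\section{Anchors and blurring}\label{sec:blur}

In this section we fix a chamber $R$, called the \emph{root}, and extend its labels to a function $f_R:X\to[0,1]$. Our definitions use only the adjacency relation, so they make sense in $\Gamma$. In small subgraphs they can be read along a clique tree.

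\subsection{Anchors}
Let $M$ be a set of tokens, called \emph{marked}. Let $H$ be an induced subgraph of $\Gamma$ containing $R$, and let $N[z]$ denote the closed neighborhood of $z$.

\begin{definition}[Anchors of vertices]
For $z\in H\setminus R$, set $A_0(z)=\varnothing$. For $i\ge1$, let $A_i(z)$ be the set of marked neighbors $w$ of $z$ in $H$ such that either $w\in R$, or $w\notin R$ and $A_{i-1}(w)\not\subseteq N[z]$.
\end{definition}

By induction, $A_i(z)$ increases with $i$, with $M$, and with $H$. Moreover, each relation $w\in A_i(z)$ has a \emph{certificate}: a set of at most $i$ vertices such that the relation holds in every induced subgraph containing $R$, $z$, and this set. Indeed, take $w$ and, if $w\notin R$, add a certificate of $a\in A_{i-1}(w)$ for some $a\notin N[z]$.

\begin{definition}[Anchors of nodes and breaks]
Let $H$ be small, with a clique tree rooted at $R$. Set $A_0(C)=\varnothing$ for all nodes $C$. The edge from a node $C$ to a child $C'$ is an \emph{$i$-break} if $C=R$ or $A_i(C)\not\subseteq C'$. For $i\ge1$, let $A_i(C)$ be the set of marked $w\in C$ such that the path from $B(w)$ to $C$ contains an $(i-1)$-break.
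\end{definition}

\begin{lemma}\label{lem:tree}
Let $H$ be small, with a clique tree rooted at $R$.
\begin{enumerate}
\item Let $C'$ be a child of $C$ and let $i\ge1$. If $CC'$ is an $(i-1)$-break, then $A_i(C')=M\cap C\cap C'$. Otherwise $A_i(C')=A_i(C)\cap C'$.
\item Let $C\ne R$ be above $C'$. The path from $C$ to $C'$ contains an $i$-break if and only if $A_i(C)\not\subseteq C'$. If it contains none, then $A_i(C')=A_i(C)$.
\item $A_i(z)=A_i(B(z))$ for all $z\in H\setminus R$.
\item A path starting at $R$ contains at most $(n+1)^i$ $i$-breaks.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This restates the definition.

(2) By induction, $A_{i-1}(C)\subseteq A_i(C)$ and every $(i-1)$-break is an $i$-break. By (1), the set $A_i$ does not change along an edge that is not an $i$-break. The first $i$-break on the path drops a vertex of $A_i(C)$, and a dropped vertex never returns.

(3) We use induction on $i$. Both sets consist of marked neighbors of $z$, so let $w$ be one. If $w\in R$, then $w$ belongs to both sets. If $w\notin R$ and $B(w)$ is below $B(z)$, then $A_{i-1}(w)\subseteq B(w)\subseteq N[z]$, and $w$ belongs to neither set. In the remaining case $B(w)\ne R$ is strictly above $B(z)$, and $w\in B(z)$. Then $A_{i-1}(w)\not\subseteq N[z]$ is equivalent to $A_{i-1}(B(w))\not\subseteq B(z)$. By (2), this is equivalent to $w\in A_i(B(z))$.

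(4) The path contains at most one $0$-break. After each $(i-1)$-break, the set $A_i$ has at most $n$ elements, and it can only shrink until the next one. Hence at most $n$ further $i$-breaks occur in between.
\end{proof}

For $z\notin R$, let $\bar A(z)$ be the set $A_J(z)$ computed in $\Gamma$ with all tokens marked. The \emph{$R$-closure} of a set $Z$ is the least superset of $Z$ that contains $\bar A(z)$ whenever it contains a vertex $z\notin R$. It does not depend on $M$.

\begin{lemma}\label{lem:closure}
Each set $\bar A(z)$ has at most $n$ elements. Each sequence $z_0,\ldots,z_k$ with $z_{i+1}\in\bar A(z_i)$ has $k\le(n+1)^J$. Hence the $R$-closure of a vertex has size bounded in terms of $n$. If $H$ contains $R$ and the $R$-closure $U$ of some set, then for all $M$, all $i\le J$, and all $z\in U\setminus R$, the set $A_i(z)$ is the same in $H$ as in $\Gamma$.
\end{lemma}

\begin{proof}
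Suppose that one of the two bounds fails. Take $R$, together with $z$ and $n+1$ members of $\bar A(z)$, or with a sequence having $k=(n+1)^J+1$. Add certificates for all the relations involved. The resulting graph has size bounded in terms of $n$ and $|T|$, so it is small. In this graph, $A_J(z)$ consists of tokens in the separator of $B(z)$. Also, $z_{i+1}\in A_J(z_i)$ forces a $J$-break on the downward path from $B(z_{i+1})$ to $B(z_i)$. This contradicts the bound on separators or Lemma~\ref{lem:tree}(4).

The last assertion follows by induction on $i$. One inclusion is monotonicity in $H$. For the other, each $w\in A_i(z)$ lies in $\bar A(z)\subseteq U$. So either $w\in R$, or $A_{i-1}(w)$ is the same in both graphs.
\end{proof}

\subsection{The functions $f_R$}
Let $\omega=(M,j)$, where $1\le j\le J$. We write $A$ for $A_j$, and \emph{break} for $j$-break.

\begin{definition}[Relays and blurring]
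A token $w$ is \emph{reliable} if $w\in R$, or if $A_{j-1}(w)=A_j(w)$ and $|A_j(w)|\le W$. A \emph{relay} is a marked reliable token. For $z\notin R$ and $1\le s\le h$, let $\cL_s(z)$ consist of
\begin{itemize}
\item the set $A(z)$, and
\item every set $K$ such that $K\in\cL_s(w)$ and $K\prec_sw$ for some relay $w\in A(z)\setminus R$.
\end{itemize}
The vertex $z$ is \emph{$s$-blurred} if $K\prec_sz$ for some $K\in\cL_s(z)$. Vertices of $R$ are never blurred.
\end{definition}

The recursion is well-founded by Lemma~\ref{lem:closure}. An $s$-blurred vertex is also $s'$-blurred for $s'\ge s$.

For a point $x$, let $\beta(x)$ be the fraction of the $\Lambda$ radii $s$ for which $x$ is $s$-blurred. If $x\in R$, let $\sigma(x)$ be its label in $R$. If $x\notin R$ and $\beta(x)<1$, then $x$ is not $1$-blurred, so some $a\in A(x)$ satisfies $a\not\prec_1x$. Choose such an $a$, and let $\sigma(x)$ be the label of $x$ in the chambers containing $a$ and $x$. This is well defined by Lemma~\ref{lem:chambers}(3). Set
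\[
f_{R,\omega}(x)=\tfrac12+\bigl(\sigma(x)-\tfrac12\bigr)\bigl(1-\beta(x)\bigr),
\]
which is understood as $1/2$ when $\beta(x)=1$.

\begin{definition}[The class $S$]
Mark each token independently with probability $n^{-1/2}$, and choose $j$ uniformly and independently in $\{1,\ldots,J\}$. Set $f_R=\EE_\omega f_{R,\omega}$ and $S=\{f_R:R\text{ is a chamber}\}$.
\end{definition}

The function $f_R$ agrees with the labels in $R$. Therefore Proposition~\ref{prop:hard} applies to $S$.

\subsection{Blurring along a clique tree}
Let $H$ be small, with a clique tree rooted at $R$. A node $D\ne R$ is \emph{$s$-alive} at a node $C$ below it if the separator of every break between $D$ and $C$ contains a relay $w$ with $A(D)\prec_sw$. In that case $D$ is also $s$-alive at all nodes between $D$ and $C$.

\begin{lemma}\label{lem:alive}
\begin{enumerate}
\item If a relay $w$ lies in $C$ and there is a break between $B(w)$ and $C$, then $w\in A(C)$.
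\item $\cL_s(z)=\{A(D):D\text{ is $s$-alive at }B(z)\}$ for all $z\in H\setminus R$.
\item If $D$ is $s$-alive at $C$ and $A(C)\prec_{s'}q$, where $s+s'\le h$, then $A(D)\prec_{s+s'}q$.
\item If $D$ is $s$-alive at $C$, then $A(D)=A(C)$ or $|A(D)|\le W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear for $w\in R$. Otherwise Lemma~\ref{lem:tree} gives $A_j(w)\not\subseteq C$. By reliability, $A_{j-1}(w)\not\subseteq C$. Hence there is a $(j-1)$-break between $B(w)$ and $C$.

(2) We use induction on the depth of $B(z)$. The node $B(z)$ is $s$-alive at itself. Suppose that $D$ is $s$-alive at $B(w)$ for a relay $w\in A(z)\setminus R$ with $A(D)\prec_sw$. Since $w$ lies in all separators between $B(w)$ and $B(z)$, the node $D$ is $s$-alive at $B(z)$. This proves one inclusion.

Conversely, let $D$ be $s$-alive at $B(z)$. If there is no break between them, then $A(D)=A(z)$. Otherwise the last such break has a relay $w$ with $A(D)\prec_sw$ in its separator. By (1) and Lemma~\ref{lem:tree}(2), $w\in A(z)$. If $B(w)$ is below $D$, then $A(D)\in\cL_s(w)$ by induction. If not, then $w\in D$, while $w\notin A(D)$ by irreflexivity. By (1), there is no break between $B(w)$ and $D$. So $w\notin R$ and $A(D)=A(w)\in\cL_s(w)$. In both cases $A(D)\in\cL_s(z)$.

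(3) If there is no break between $D$ and $C$, then $A(D)=A(C)$. Otherwise the last break provides a relay $w\in A(C)$ with $A(D)\prec_sw\prec_{s'}q$.

(4) Suppose that there is a break between $D$ and $C$. The first one, say $C_1C_2$, has in its separator a relay $w$ with $A(D)\prec_sw$. Thus $w\notin A(D)=A(C_1)$. By (1), there is no break between $B(w)$ and $C_1$. Hence $w\notin R$ and $A(D)=A(w)$. This set has at most $W$ elements because $w$ is reliable.
\end{proof}

\section{The fat-shattering dimension}\label{sec:fat}

Suppose that $S$ $\gamma$-shatters a set $Z$ of size $t\le n$, with thresholds $\tau$ and functions $f_{R_\varepsilon}$, $\varepsilon\in\{-1,1\}^Z$. We assume that $n$ is at least a large constant times $1/\gamma$.

\subsection{A common clique tree}
Let $H$ be induced by the following vertices:
\begin{itemize}
\item for every $\varepsilon$, the chamber $R_\varepsilon$ and the $R_\varepsilon$-closure of $Z$;
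\item for all adjacent $z,z'\in Z$ with $z'\not\prec_1z$, the token of $z$ in the chambers containing $z$ and $z'$.
\end{itemize}
The graph $H$ does not depend on $\omega$. By Lemma~\ref{lem:closure} it is small, and all values $f_{R_\varepsilon,\omega}(z)$, $z\in Z$, can be computed in $H$. From now on, anchors, relays, and blurring refer to $H$.

Fix a clique tree of $H$. Each $R_\varepsilon$ is one of its nodes. Assign each $z\in Z$ to a node containing it. Choose a node $C_0$ such that each component of the tree minus $C_0$ receives at most $t/2$ points. For $R=R_\varepsilon$, let $Z_R$ be the set of $z\in Z$ lying in some node outside the component of $R$. If $R=C_0$, set $Z_R=Z$. Then $|Z_R|\ge t/2$, and there are at most $t+1$ distinct sets $Z_R$.

Fix $R=R_\varepsilon\ne C_0$ and root the tree at $R$. Note that whenever $\sigma(z)$ is defined for $z\in Z$, it is the label of $z$ in $\Delta(B(z))$, because $A(z)\subseteq B(z)$. Let $F$ be the separator of $C_0$, and let $Q$ be the set of its at most $n$ tokens. Order $Q$ by birth nodes, from the root downwards, breaking ties in a fixed way.

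\begin{definition}[Good choices]
The pair $\omega$ is \emph{good} for $R$ if the following conditions hold.
\begin{itemize}
\item[(G1)] All tokens of $C_0$ are reliable, and $|A(C_0)|\le W$.
\item[(G2)] For each radius $s$, if $Q$ has at least $\theta$ tokens that are $s$-blurred, then one of the first $\theta$ of them is marked.
\item[(G3)] For each initial segment $Q'$ of $Q$ and each $v\in Q'$, the set $\{w\in Q':w\not\prec_{h/2}v\}$ has fewer than $\theta$ elements or contains a marked token.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:good}
The pair $\omega$ is good for $R$ with probability at least $1-\gamma/8$.
\end{lemma}

\begin{proof}
Condition (G1) concerns at most $n+1$ nodes $C\ne R$, namely $C_0$ and the birth nodes of the tokens of $Q\setminus R$. For each of them, the sets $A_i(C)$ increase with $i$ and consist of marked tokens of the separator of $C$. More than $W$ of these tokens are marked with probability at most $2^{-W}$. For any given $M$, at most $n$ values of $j$ satisfy $A_{j-1}(C)\ne A_j(C)$. Thus (G1) fails with probability at most $(n+1)(2^{-W}+n^{-2})$.

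Whether a token $v$ is $s$-blurred depends only on $j$ and on the marks of tokens born strictly above $B(v)$. Fix $j$ and the marks outside $Q$, and reveal the marks of $Q$ in order. We learn whether a token is $s$-blurred before we see its mark. Hence (G2) fails with probability at most $\Lambda(1-n^{-1/2})^\theta\le\Lambda n^{-4}$.

Finally, (G3) concerns at most $n^2$ fixed sets. So it fails with probability at most $n^{-2}$. The sum of the three bounds is $O(1/n)$.
\end{proof}

\subsection{One region for each radius}
Let $\omega$ be good for $R$, and let $s$ be a radius. Let $C_s$ be the birth node of the first marked $s$-blurred token of $Q$. If there is no such token, set $C_s=C_0$. Let $D_s$ be the highest node that is $s$-alive at $C_s$, and set $K_s=A(D_s)$. The edge entering $D_s$ is a break, since otherwise the parent of $D_s$ would be $s$-alive at $C_s$ too.

\begin{lemma}\label{lem:region}
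\begin{enumerate}
\item The node $D_s$ is $2s$-alive at $C_0$, and $|K_s|\le W$.
\item Let $D$ be $s$-alive at some node between $C_s$ and $C_0$, both included. Then $A(D)\prec_sq$ implies $K_s\prec_{3s}q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion is clear if $C_s=C_0$. Otherwise let $w$ be the token defining $C_s$. It is a relay by (G1). By Lemma~\ref{lem:alive}(2), $A(D)\prec_sw$ for some $D$ that is $s$-alive at $C_s$. The node $D_s$ is above $D$, hence $s$-alive at $D$. Lemma~\ref{lem:alive}(3) gives $K_s\prec_{2s}w$. Since $w$ lies in every separator between $C_s$ and $C_0$, the node $D_s$ is $2s$-alive at $C_0$. The bound on $|K_s|$ follows from Lemma~\ref{lem:alive}(4) and (G1).

(2) If $D$ is above $C_s$, then it is $s$-alive at $C_s$. So in all cases $D$ is below $D_s$. By (1), $D_s$ is $2s$-alive at $D$. Now apply Lemma~\ref{lem:alive}(3).
\end{proof}

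For $z\in Z_R$, let $B_0(z)$ be the node containing $z$ that is closest to $C_0$. It equals $C_0$ if $z\in F$, and $B(z)$ otherwise.

\begin{definition}[Shading]
A point $z\in Z_R$ is \emph{$s$-shaded} if at least one of the following holds:
\begin{itemize}
\item[(i)] $K_s\prec_{3s}z$, and the separator of every break between $C_0$ and $B_0(z)$ contains a relay $w$ with $K_s\prec_{3s}w$;
\item[(ii)] $A(D)\prec_sz$ for some node $D$ strictly below $C_0$ that is $s$-alive at $B_0(z)$.
\end{itemize}
Let $\beta^*(z)$ be the fraction of radii $s$ for which $z$ is $s$-shaded, and let $\sigma^*(z)$ be the label of $z$ in $\Delta(B_0(z))$. Define $\varphi_{R,\omega}:Z_R\to[0,1]$ by
\[
\varphi_{R,\omega}(z)=\tfrac12+\bigl(\sigma^*(z)-\tfrac12\bigr)\bigl(1-\beta^*(z)\bigr).
\]
\end{definition}

If $R=C_0$, we call every $\omega$ good and set $\varphi_{R,\omega}=f_{R,\omega}|_Z$.

\begin{proposition}\label{prop:approx}
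If $\omega$ is good for $R$, then $|f_{R,\omega}(z)-\varphi_{R,\omega}(z)|\le1/(2\Lambda)$ for all but at most $4\Lambda\theta$ points $z\in Z_R$.
\end{proposition}

\begin{proof}
We may assume that $R\ne C_0$. Suppose that for every radius $s$,
\begin{equation}\label{eq:sandwich}
z\text{ is $s$-blurred}\ \Longrightarrow\ z\text{ is $s$-shaded}\ \Longrightarrow\ z\text{ is $3s$-blurred}.
\end{equation}
Then $\beta(z)\le\beta^*(z)\le\beta(z)+1/\Lambda$. If moreover $\sigma(z)=\sigma^*(z)$ whenever $\sigma(z)$ is defined, then the required inequality holds at $z$.

\smallskip\noindent\textbf{Case 1.} $z\in Z_R\setminus F$.

Here $B_0(z)=B(z)$, so the labels agree. Let $z$ be $s$-blurred, say $A(D)\prec_sz$ with $D$ $s$-alive at $B(z)$. If $D$ is strictly below $C_0$, then (ii) holds. Otherwise $D$ is $s$-alive at $C_0$. Then (i) follows from Lemma~\ref{lem:region}(2), applied to $z$ and to the relays keeping $D$ alive.

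Conversely, (ii) implies that $z$ is $s$-blurred. Condition (i) and Lemma~\ref{lem:region}(1) imply that $D_s$ is $3s$-alive at $B(z)$, and so $z$ is $3s$-blurred. Thus \eqref{eq:sandwich} holds.

\smallskip\noindent\textbf{Case 2.} $z\in Z\cap F$.

Here $z$ is $s$-shaded if and only if $K_s\prec_{3s}z$. By asymmetry, at most one point $z\in Z\cap F$ satisfies $z'\prec_1z$ for all other $z'\in Z\cap F$. Discard it. For any other $z$, let $v_z$ be its token in $\Delta(C_0)$. This token lies in $H$ by construction. By Lemma~\ref{lem:chambers}(3), it also lies in the chamber of the parent of $C_0$. Hence $v_z\in Q$.

Every node containing $v_z$ contains $z$, so $B(z)$ is above $B(v_z)$. Call $z$ \emph{flipped} if $B(z)\ne B(v_z)$. In that case $z$ lies in the separator of $B(v_z)$ and has different tokens in the chambers on the two sides of it. By Lemma~\ref{lem:chambers}(3),
\begin{equation}\label{eq:flip}
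u\prec_1z\quad\text{for every vertex $u\ne z$ in the separator of }B(v_z).
\end{equation}
In particular $A(v_z)\prec_1v_z$, so the token $v_z$ of a flipped point is $1$-blurred.

For each radius $s$, discard three further sets of points.

(a) Discard the points $z$ such that $v_z$ is $s$-blurred and is born strictly above $C_s$. All $s$-blurred tokens of $Q$ born strictly above $C_s$ are unmarked. By (G2), there are fewer than $\theta$ of them.

(b) Let $Q'$ be the initial segment of tokens of $Q$ born strictly above $D_s$. Discard the points $z$ with $v_z\in Q'$ and $K_s\prec_{3s}z$, and let $k$ be their number. The edge entering $D_s$ is a break. By (G1) and Lemma~\ref{lem:alive}(1), all marked tokens of $Q'$ therefore belong to $K_s$. Since $3s\le h/2$, condition (G3) shows that for each discarded $z$, fewer than $\theta$ tokens $w\in Q'$ satisfy $w\not\prec_{h/2}v_z$. By asymmetry, the $k$ tokens $v_z$ form at least $k^2/2$ ordered pairs $(w,v)$ with $w\not\prec_{h/2}v$, including those with $w=v$. Hence $k\le2\theta$.

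(c) Discard the points $z$ born strictly above $D_s$ for which $v_z$ is born below $D_s$. These points are flipped. If $z$ and $z'$ were two of them, then $z'$ would lie in the separator of $B(v_z)$. By \eqref{eq:flip} we would have $z'\prec_1z$, and symmetrically $z\prec_1z'$. So there is at most one such point.

In total, at most $1+3\Lambda\theta\le4\Lambda\theta$ points are discarded. Let $z$ be a remaining point. If $v_z$ is $s$-blurred, then it is born below $C_s$ by (a), and $z$ is $s$-shaded by Lemma~\ref{lem:region}(2). If $z$ is $s$-shaded, then $v_z$ is born below $D_s$ by (b), and so is $z$ by (c). Then $z$ is $3s$-blurred by Lemma~\ref{lem:region}(1).

If $z$ is not flipped, then $z$ and $v_z$ have the same birth node and the same position. Hence \eqref{eq:sandwich} holds, and both $\sigma(z)$ and $\sigma^*(z)$ are the label of $v_z$. If $z$ is flipped, then it is $s$-shaded and $3s$-blurred for every radius $s$. Hence $\varphi_{R,\omega}(z)=1/2$ and $\beta(z)\ge1-1/\Lambda$. The inequality then holds whatever $\sigma(z)$ is.
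\end{proof}

\subsection{Counting the approximations}
For fixed $\omega$, let $\Phi_\omega$ be the set of all functions $\varphi_{R,\omega}$, where $R$ ranges over the roots $R_\varepsilon$ for which $\omega$ is good.

\begin{proposition}\label{prop:count}
For every $\omega$ we have $\ln(|\Phi_\omega|+1)\le\kappa$, where $\kappa=O(\Lambda h\sqrt n\log n)$.
\end{proposition}

\begin{proof}
The root $C_0$ contributes at most one function. For the other roots, fix the domain $Z_R$ in one of at most $n+1$ ways. This fixes the labels $\sigma^*$ and the subtree $\mathcal T$ formed by the paths from $C_0$ to the nodes $B_0(z)$, $z\in Z_R$. This subtree lies below $C_0$ for every root with the given domain. Let $V$ be the set of tokens in the separators between $C_0$ and its children in $\mathcal T$. Then $|V|\le n^2$.

First, record the sets $A_i(C_0)\cap V$ for $i\le j$, and the least $i\le j$, if any, with $A_i(C_0)\not\subseteq V$. The sets $A_i(C_0)$ are nested and have at most $W$ elements. So there are at most $(n^2J+1)^W(J+1)$ records. By Lemma~\ref{lem:tree}(1), the record determines, for all $i\le j$, the $i$-breaks of $\mathcal T$ and the sets $A_i(C)$ for all nodes $C\ne C_0$ of $\mathcal T$. It therefore determines which tokens born at these nodes are reliable. All tokens of $C_0$ are reliable by (G1). Hence the record determines all relays in the separators of $\mathcal T$, and it determines condition (ii) of shading.

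Condition (i) depends in addition only on the set $\{q\in T:K_s\prec_{3s}q\}$. If this set contains no position of a point of $Z$, then (i) fails for all $z$. Otherwise it is an intersection of at most $W$ sets $\{q:p\prec_{3s}q\}$, each containing such a position. By Lemma~\ref{lem:pos}(3), there are at most $n\nu$ sets of this kind. Altogether,
\[
|\Phi_\omega|\le1+(n+1)(n^2J+1)^W(J+1)\bigl((n\nu+1)^W+1\bigr)^\Lambda .
\]
The result follows from $\nu\le n^{h+1}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assertion (2) follows from Proposition~\ref{prop:hard}, whose proof uses only the binary samples of the chambers. For (1), let $Z$ be as above and set
\[
\Xi(\varepsilon,\omega)=\max\Bigl\{0,\ \max_{\varphi\in\Phi_\omega}\ \sum_{z\in\operatorname{dom}\varphi}\varepsilon_z(\varphi(z)-\tau_z)\Bigr\}.
\]
Fix $\varepsilon$ and let $R=R_\varepsilon$. By Lemma~\ref{lem:good} and Proposition~\ref{prop:approx},
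\[
\frac{\gamma t}2\le\EE_\omega\sum_{z\in Z_R}\varepsilon_z\bigl(f_{R,\omega}(z)-\tau_z\bigr)\le\frac{\gamma t}8+\frac t{2\Lambda}+4\Lambda\theta+\EE_\omega\,\Xi(\varepsilon,\omega).
\]
The family $\Phi_\omega$ does not depend on $\varepsilon$. For each $\omega$, inequality \eqref{eq:max} and Proposition~\ref{prop:count} bound the average of $\Xi(\varepsilon,\omega)$ over $\varepsilon$ by $\sqrt{2t\kappa}$. Since $1/(2\Lambda)\le\gamma/8$, averaging over $\varepsilon$ gives
\[
\frac{\gamma t}4\le4\Lambda\theta+\sqrt{2t\kappa}.
\]
Therefore
\[
t\le\max\{32\Lambda\theta/\gamma,\ 128\kappa/\gamma^2\}\le c_1^{1/\gamma}\sqrt n\log n
\]
for an absolute constant $c_1$.

Choose $c\ge c_1$ so large that, for $n\ge c^{1/\gamma}$, the last expression is less than $n$ and our assumption on $n$ holds. Then no set of size $n$ is $\gamma$-shattered. Hence the bound applies to all $\gamma$-shattered sets.
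\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one}]
Take the largest $n$ with $c^{1/\gamma}\sqrt n\log n\le d-1$. Then $n\ge c_\gamma d^2/\log^2d$. For each $b$, let $S_b\subseteq[0,1]^{X_b}$ be given by Theorem~\ref{thm:main}, with the sets $X_b$ disjoint. Extend the functions of $S_b$ by the value $1/2$ outside $X_b$, and let $S=\bigcup_bS_b$. This class has no $(n,b)$-compression scheme for any $b$.

Let $Z$ be $\gamma$-shattered by $S$, and let $z\in Z\cap X_b$. One of the two signs at $z$ excludes the value $1/2$, and so forces the function to lie in $S_b$. Hence $S_b$ $\gamma$-shatters $Z\setminus\{z\}$, and this set must lie in $X_b$. Thus $|Z|\le d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Use the class of Theorem~\ref{thm:main} with $\gamma=1/(2L)$. Multiply its values by $L$ and round them to a nearest integer. A rounded value at most $a-1$ comes from a value at most $a/L-\gamma$. A rounded value at least $a+1$ comes from a value at least $a/L+\gamma$. So every gap-shattered set is $\gamma$-shattered by the original class. Rounding does not change the samples of the chambers, so Proposition~\ref{prop:hard} applies after rescaling.
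\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The bound of Theorem~\ref{thm:main} remains $n^{1/2+o(1)}$ when $\gamma$ tends to $0$, provided $1/\gamma=o(\log n)$. The exponent $2$ is therefore not an artifact of a coarse scale. The proof does need some gap, however. It compares a region of radius $s$ with a region of radius $3s$, and it gives no control over the points between the two. So it bounds neither the pseudo-dimension of $S$ nor the VC-dimension of a class obtained by thresholding $S$. The binary conjecture remains open. Our result shows that a proof of it cannot extend to the fat-shattering dimension, in the way that the argument of \cite{MY} was extended in \cite{HKS}.

For real-valued classes at a fixed accuracy and a sufficiently small fixed scale, the optimal compression size now lies between $\Omega(d^2/\log^2d)$ and $2^{O(d)}$. It would be interesting to know whether the nearly quadratic upper bound of \cite{Cai} extends from the pseudo-dimension to the fat-shattering dimension. By Corollary~\ref{cor:one}, such an extension would be optimal up to logarithmic factors.

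\begin{thebibliography}{99}

\bibitem{AAD} N. Alon, H. Attiya, S. Dolev, S. Dubois, M. Potop-Butucaru, and S. Tixeuil. Practically stabilizing SWMR atomic memory in message-passing systems. \emph{J. Comput. System Sci.} 81, 2015.

\bibitem{ABCH} N. Alon, S. Ben-David, N. Cesa-Bianchi, and D. Haussler. Scale-sensitive dimensions, uniform convergence, and learnability. \emph{J. ACM} 44, 1997.

\bibitem{AHHM} N. Alon, S. Hanneke, R. Holzman, and S. Moran. A theory of PAC learnability of partial concept classes. In \emph{FOCS}, 2021.

\bibitem{AHL} Y. Anbalagan, H. Huang, S. Lovett, S. Norin, A. Vetta, and H. Wu. Large supports are required for well-supported Nash equilibria. In \emph{APPROX/RANDOM}, 2015.

\bibitem{BCHL} S. Ben-David, N. Cesa-Bianchi, D. Haussler, and P. Long. Characterizations of learnability for classes of $\{0,\ldots,n\}$-valued functions. \emph{J. Comput. System Sci.} 50, 1995.

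\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{BCDMY} N. Brukhim, D. Carmon, I. Dinur, S. Moran, and A. Yehudayoff. A characterization of multiclass learnability. In \emph{FOCS}, 2022.

\bibitem{Cai} Y. Cai, V. Gupta, Y. Jiang, C. Liaw, A. Mehta, S. Moran, G. Velegkas, D. Wang, and M. K. Warmuth. Near-quadratic sample compression for all VC classes. arXiv:2611.25011, 2026.

\bibitem{CCMW} J. Chalopin, V. Chepoi, S. Moran, and M. K. Warmuth. Unlabeled sample compression schemes and corner peelings for ample and maximum classes. \emph{J. Comput. System Sci.} 127, 2022.

\bibitem{CM} V. Chepoi and M. Maat. Ample sets in Cartesian products. arXiv:2607.04014, 2026.

\bibitem{FW} S. Floyd and M. K. Warmuth. Sample compression, learnability, and the Vapnik--Chervonenkis dimension. \emph{Machine Learning} 21, 1995.

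\bibitem{Ga} F. Gavril. The intersection graphs of subtrees in trees are exactly the chordal graphs. \emph{J. Combin. Theory Ser. B} 16, 1974.

\bibitem{HKS} S. Hanneke, A. Kontorovich, and M. Sadigurschi. Sample compression for real-valued learners. In \emph{ALT}, 2019.

\bibitem{KS} M. Kearns and R. Schapire. Efficient distribution-free learning of probabilistic concepts. \emph{J. Comput. System Sci.} 48, 1994.

\bibitem{LW} N. Littlestone and M. K. Warmuth. Relating data compression and learnability. Manuscript, 1986.

\bibitem{MW} S. Moran and M. K. Warmuth. Labeled compression schemes for extremal classes. In \emph{ALT}, 2016.

\bibitem{MY} S. Moran and A. Yehudayoff. Sample compression schemes for VC classes. \emph{J. ACM} 63, 2016.

\bibitem{Ot} M. Otto. Highly acyclic groups, hypergraph covers, and the guarded fragment. \emph{J. ACM} 59, 2012.

\bibitem{Pa} C. Pabbaraju. Multiclass learnability does not imply sample compression. In \emph{ALT}, 2024.

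\bibitem{Pa2} C. Pabbaraju. Optimal unambiguous DNFs and Alon--Saks--Seymour. arXiv:2608.02533, 2026.

\bibitem{ZYW} G. Zhang, Z. Yang, and X. Wang. An agnostic sample compression scheme for squared loss of near-linear size in the fat-shattering dimension. arXiv:2609.29696, 2026.

\end{thebibliography}

\end{document}
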